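\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Hecke Algebras for Log Terminal Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The definition of the Hecke algebra of a complex reflection group makes sense
for any germ of a divisor with multiplicities on a normal variety. We prove
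that the resulting algebra is finite dimensional for every Kawamata log
terminal germ and all complex parameters. In dimension $n$, its dimension is
at most $n^n$ divided by the normalized volume of the germ, and this bound is
sharp. The inequality contains both the Brou\'e--Malle--Rouquier dimension
bound in characteristic zero and the finiteness of the local fundamental
groups of log terminal singularities.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a finite complex reflection group acting on a vector space $V$. Its
Hecke algebra is a quotient of the group algebra of the fundamental group of
the discriminant complement in $V/G$. One requires that a small loop around
the image of a mirror satisfy a polynomial equation, whose degree is the order
of the pointwise stabilizer of the mirror. This algebra governs the monodromy
of the operators of Dunkl and Opdam \cite{DO}, who suggested that it should
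account for the composition factors of their polynomial module. They had to
assume that it is spanned by $|G|$ elements, as conjectured in \cite{BMR}. In
this paper we identify a property of the discriminant which forces this
finiteness, and the invariant which replaces $|G|$ when there is no group.

Let $x$ be a point of a normal complex variety $X$ of dimension $n$, and let
$\Delta=\sum(1-1/e_i)D_i$ be a divisor, with integers $e_i\geq2$. Remove from
a small neighborhood of $x$ the singular locus and the $D_i$. In the group
algebra of the fundamental group of what remains, impose a polynomial relation
of degree $e_i$ on the loops around $D_i$. Call the quotient $\cH$. Our main
result, Theorem \ref{thm:main}, says that \emph{if $(X,\Delta)$ is Kawamata
log terminal (klt), then for every choice of the polynomials}
\begin{equation}\label{eq:main}
\dim_\C\cH\leq\frac{n^n}{\hvol(x,X,\Delta)}.
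\end{equation}
Here $\hvol$ is the normalized volume of C.~Li \cite{Li1}. The following are
special cases:
\begin{enumerate}
\item[(i)] For $X=V/G$ the right hand side is $|G|$. So \eqref{eq:main} is
sharp, and it gives the bound of \cite{BMR} in characteristic zero without the
classification of reflection groups.
\item[(ii)] For the polynomials $T^{e_i}-1$, the algebra $\cH$ is the group
algebra of the regional fundamental group of $(X,\Delta,x)$. We recover
Braun's theorem \cite{Br} that this group is finite, together with the bound
of Xu and Zhuang \cite{XZ1} for its order.
\item[(iii)] On a klt germ there are only finitely many irreducible local
systems with the prescribed local relations, all ranks taken together. The
squares of their ranks add up to at most $n^n/\hvol$.
\item[(iv)] The Hecke algebras of a log Fano pair are finite dimensional,
whatever its singularities.
\end{enumerate}

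Dunkl operators produce representations of $\cH$, but they give no control
over modules of infinite dimension. The known proofs for groups work on a
covering space, and a general Hecke algebra has none. We replace the covering
space by a plurisubharmonic function with many branches, in which a linear
relation between branches becomes an inequality. The function is a limit of
finite Poincar\'e series, so that no norm on $\cH$ is needed. If $\cH$ is
large, the function can be given a deep pole. On the other hand, the maximum
principle in a tube around a suitable curve bounds the depth of the pole. The
Hecke relations enter once, to carry the maximum principle across the mirrors.
This is the content of Section 2, which treats cones. In Section 3 we
degenerate a klt germ to a cone, and use K-stability to find nearly optimal
curves.

For reflection groups, Losev \cite{Lo} showed by means of rational Cherednik
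algebras that the \emph{finite dimensional} quotients of $\cH$ have dimension
at most $|G|$. The published proofs that $\cH$ itself is finite dimensional
rest on the classification; see \cite{E2}, and \cite{CCPP} for recent work on
these algebras. Hecke algebras of orbifolds were introduced by Etingof
\cite{E1}. Finiteness of the local fundamental group of a klt germ was
conjectured by Koll\'ar, and was proved for the profinite completion by Xu
\cite{Xu} before the work of Braun. We know of no earlier bound for $\cH$
that applies to general klt germs.

Our counting argument descends from those of Siegel and Andreotti \cite{An}.
The use of a curve with positive normal bundle to bound a fundamental group
goes back to Nori \cite{No}; see \cite{NR} for its $L^2$ version and \cite{BC}
for degree bounds of a similar kind. The reduction to cones follows the
strategy of \cite{Xu,TX,Br}, and the slope estimate in Section 3 adapts
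arguments of \cite{Ti,Gu,Li2,DGP}. We work over $\C$ throughout, and make no
claim about Hecke algebras over the integers.

\section{Hecke algebras for cones}
\subsection{Cones and test curves}
Let $R=\bigoplus_{l\geq0}R_l$ be a finitely generated normal graded domain of
dimension $n$, with $R_0=\C$, and let $Z=\operatorname{Spec}R$. We define
$\vol(R)$ by
\[
\sum_{l\leq m}\dim R_l\sim\vol(R)\,m^n/n!\qquad(m\to\infty).
\]
Fix a nonzero homogeneous $b\in R$ of positive degree such that
$U=\{b\neq0\}$ is smooth. To each irreducible component $D_i$ of $\{b=0\}$ we
attach a monic polynomial $P_i$ of degree $e_i\geq1$, with $P_i(0)\neq0$. A
\emph{meridian} of $D_i$ is a conjugate of a small loop around a general point
of $D_i$. The Hecke algebra is
\[
\cH=\C[\pi_1(U)]\big/\big(P_i(\gamma):\gamma\text{ a meridian of }D_i\big).
\]

Let $Z^\circ$ be the complement of the singular loci of $Z$ and of
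$\bigcup D_i$. We view it as an orbifold, with charts
$(\xi,y)\mapsto(\xi^{e_i},y)$ along $D_i$.

\begin{dfn}
A test curve consists of a smooth connected projective curve $C$, a line
bundle $L$ of degree $k>0$ on $C$, and a $\C^\times$-equivariant morphism
$\iota:\hat C\to Z^\circ$, where $\hat C$ is the complement of the zero
section in $L^{-1}$. We require that $\iota(\hat C)$ meet $U$, and that the
divisor $\iota^*D_i$ be divisible by $e_i$ for each $i$.
\end{dfn}

The map $\iota$ lifts to the orbifold charts. The pullback of the orbifold
tangent bundle descends to a bundle $\cT$ of rank $n$ on $C$. We put
\[
\nu(C)=\mu_{\min}(\cT)/k,
\]
where $\mu_{\min}$ is the least slope of a nonzero quotient bundle.

Fix a test curve. Then $\bar N=(\hat C\times Z)/\C^\times$ is a bundle over
$C$ with fiber $Z$, and $\iota$ defines a section of it. The pullback of $L$
to $\bar N$ is again denoted by $L$. The ring $S=\bigoplus S_m$ with
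\[
S_m=H^0(\bar N,L^m)=\bigoplus_lH^0(C,L^{m-l})\otimes R_l
\]
is a finitely generated domain, and $\bar N$ is open in
$\operatorname{Proj}S$. By Riemann--Roch,
\begin{equation}\label{eq:count}
\dim S_m\sim k\vol(R)\,m^{n+1}/(n+1)!.
\end{equation}
Put $\beta=(b\circ\iota)\otimes b\in S$ and $N=\{\beta\neq0\}\subset\bar N$.
This is a smooth affine variety of dimension $n+1$. It is fibered over
$C^\circ=\{b\circ\iota\neq0\}$, with fiber $U$.

Choose $c_0\in C^\circ$, and a point $z_0$ of the universal cover $\tilde N$
which lies above the value of the section at $c_0$. Write $\hat C^\circ$ for
the part of $\hat C$ over $C^\circ$. The group $\Pi=\pi_1(N)$ is the quotient
of $\pi_1(\hat C^\circ)\times\pi_1(U)$ by the central element given by an
orbit of the unit circle. Hence $\Pi$ acts on $\cH$ by
$(g',g)\cdot a=g\,a\,\iota(g')^{-1}$. This defines a local system on $N$,
possibly of infinite rank, with three evident properties:
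\begin{enumerate}
\item[(H1)] The orbit $\Pi\cdot1$ spans $\cH$.
\item[(H2)] The vector $1$ is fixed by the loops contained in the section.
\item[(H3)] A meridian of $D_i$ in a fiber of $N\to C^\circ$ acts by an
operator annihilated by $P_i$.
\end{enumerate}
For $z\in\tilde N$ let $v(z)$ be the vector obtained by parallel transport of
$1$ from $z_0$ to $z$. It lies in the stalk at the image of $z$ in $N$. A
linear relation $\sum r_gv(gz)=0$ holds if and only if
$\sum r_g\,g^{-1}\cdot1=0$.

We write $dd^c=\frac{i}{\pi}\partial\bar\partial$, and we fix a hermitian
metric on $L$ with curvature form $\omega>0$ on $C$. A function $\phi$ is
called $a\omega$-psh if it is locally the sum of a plurisubharmonic (psh)
function and a smooth one, and $dd^c\phi+a\omega\geq0$.

\subsection{Truncated Poincar\'e series}
Choose a closed embedding $u$ of $N$ in an affine space which sends the image
of $z_0$ to the origin, and put $\vartheta=\log(1+|u|^2)$. Functions on $N$
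are also regarded as functions on $\tilde N$.

\begin{lem}\label{lem:poincare}
Let $\epsilon>0$, and let $g_1,\dots,g_h\in\Pi$ be such that the vectors
$g_j^{-1}\cdot1$ are linearly independent. There exist holomorphic functions
$F_{i,m}$ on $\tilde N$ $(1\leq i\leq h,\ m\geq1)$ with the following
properties, in which the limits $m\to\infty$ are locally uniform.
\begin{enumerate}
\item[(i)] $F_{i,m}(g_jz_0)=\delta_{ij}$.
\item[(ii)] $\frac1m\log|F_{i,m}|\leq2\epsilon\vartheta+o(1)$.
\item[(iii)] If $\sum r_g\,g^{-1}\cdot1=0$, then
$\frac1m\log|\sum r_gF_{i,m}(gz)|\to-\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a locally finite partition of unity on $N$ with supports in small balls,
and lift its members to compactly supported functions $\chi_j$ on $\tilde N$.
With $|\gamma|$ the word length in $\Pi$, put
\[
\lambda(z)=\sum_{j,\gamma}\max(|\gamma|-r,0)\,\chi_j(\gamma^{-1}z).
\]
We fix $r$ so large that $\lambda=0$ near $z_0$. Over a compact subset of $N$
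the function $\lambda$ is proper. Its derivatives are bounded there, since
the lengths of the elements $\gamma$ that contribute at one point differ by a
bounded amount.

Let $K\geq1$. For small $\eta>0$ the function $\vartheta-\eta\lambda$ is psh
on $\{\vartheta<K+1\}$. Hence
\[
\psi=\max(\vartheta-\eta\lambda,\ 2\vartheta-K)
\]
is a continuous psh function on $\tilde N$. It satisfies
$\psi\leq2\vartheta$, it is nonnegative near $z_0$, and it equals
$2\vartheta-K$ outside the compact set $Q=\{\vartheta+\eta\lambda\leq K\}$.

Let $\Omega$ be a smooth $(n+1,0)$-form supported in a small ball around
$z_0$, holomorphic and nonzero near $z_0$. The manifold $\tilde N$ is Stein.
Apply the $L^2$ estimate for $(n+1,1)$-forms \cite{De}, with the K\"ahler form
$dd^c\vartheta$ and the weight
$2\epsilon m\psi+\vartheta+2(n+1)\log|u|$. It gives solutions of
$\bar\partial\Omega_m=\bar\partial\Omega$ whose weighted norms are bounded
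independently of $m$. The logarithmic term forces $\Omega_m$ to vanish on
$\Pi z_0$. Contract $\Omega-\Omega_m$ with a suitable holomorphic section of
$\bigwedge^{n+1}T_N$. We obtain holomorphic functions $f_m$ with $f_m(z_0)=1$
and $f_m(\gamma z_0)=0$ for $\gamma\neq1$. By the mean value inequality,
$\frac1m\log|f_m|\leq\epsilon\psi+o(1)$ locally uniformly.

Choose linear forms $\ell_i$ on $\cH$ with
$\ell_i(g_j^{-1}\cdot1)=\delta_{ij}$. For a finite set $B\subset\Pi$
containing the $g_j^{-1}$, put
\[
F_{i,m}(z)=\sum_{\gamma\in B}\ell_i(\gamma\cdot1)f_m(\gamma z).
\]
Then (i) and (ii) hold. For a relation as in (iii) we have
\[
\sum_gr_gF_{i,m}(gz)=\sum_\gamma f_m(\gamma z)
\sum_{g:\ \gamma g^{-1}\in B}r_g\,\ell_i(\gamma g^{-1}\cdot1).
\]
Let $z$ range over a compact set $Q'$. Only finitely many $\gamma$ satisfy
$\gamma Q'\cap Q\neq\emptyset$, and for these the inner sum vanishes if $B$ is
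large. The remaining terms are finite in number, with coefficients independent
of $m$. So on $Q'$ the expression in (iii) is at most
$2\epsilon\vartheta-\epsilon K+o(1)$.

The space of relations has a countable basis. For each integer $K$, carry out
the construction for the first $K$ basis relations and the $K$-th member of a
compact exhaustion of $\tilde N$. Then let $K$ tend to infinity sufficiently
slowly with $m$.
\end{proof}

\subsection{A plurisubharmonic function}
Let $(t,w)=(t,w_1,\dots,w_n)$ be local coordinates centered at $z_0$.

\begin{prop}\label{prop:psh}
Let $h\leq\dim\cH$ be an integer, and let $\nu,c>0$ satisfy
$h\vol(R)\nu^n>c^{n+1}$. For every $a>1$ there is an $a\omega$-psh function
$\phi\not\equiv-\infty$ on $\tilde N$ such that:
\begin{enumerate}
\item[(i)] If $z,z_1,\dots,z_r$ lie over one point of $N$ and $v(z)$ is in the
span of the $v(z_j)$, then $\phi(z)\leq\max_j\phi(z_j)$.
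\item[(ii)] Near $z_0$ we have
$\phi\leq c\max(k\log|t|,\ \nu^{-1}\log|w|)+O(1)$.
\item[(iii)] For some $\epsilon>0$ we have $\phi\leq\epsilon\log|\beta|+O(1)$,
uniformly over each compact subset of $\bar N$.
\end{enumerate}
\end{prop}
\begin{proof}
By (H1) we can apply Lemma \ref{lem:poincare}, with an $\epsilon$ to be fixed
below. The number of monomials $t^iw^j$ with $i/k+\nu|j|<cm$ is asymptotic to
\[
k\,(cm)^{n+1}\big/\big(\nu^n(n+1)!\big).
\]
For large $m$ this is less than $h\dim S_m$, by \eqref{eq:count}. So there are
$s_{1,m},\dots,s_{h,m}\in S_m$, not all zero, such that none of these
monomials occurs in the Taylor series at $z_0$ of
\[
F_m=\sum_is_{i,m}F_{i,m},
\]
written in a local frame of $L$.

Let $\varphi_0=\frac1{2m_0}\log\sum|s_j|^2$, where $(s_j)$ is a basis of
$S_{m_0}$ and $m_0$ is sufficiently divisible. For $0\neq s\in S_m$, the
function $\frac1m\log|s|-\varphi_0$ is $\theta$-psh on a resolution of
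$\operatorname{Proj}S$, for one fixed smooth form $\theta$. The $\theta$-psh
functions with supremum $0$ form a compact subset of $L^1$. After scaling
$F_m$ and passing to a subsequence, we may therefore assume that
$\frac1m\log|s_{i,m}|\leq\varphi_0$ for all $i$, and that this sequence
converges in $L^1_{loc}(N)$ for one index $i=i_0$. In particular,
\[
\tfrac1m\log|F_m|\leq\varphi_0+2\epsilon\vartheta+o(1).
\]

Let $J_m(z)=\det(F_{i,m}(g_jz))$. The psh functions $\frac1m\log|J_m|$ are
locally uniformly bounded above and vanish at $z_0$. So we may assume that
they too converge in $L^1_{loc}$. By Cramer's rule, $J_ms_{i_0,m}$ is a
combination of the $F_m(g_jz)$, with coefficients that are locally
$e^{O(m)}$. Hence $\frac1m\log|F_m|$ does not tend to $-\infty$ locally
uniformly. A subsequence converges, in $L^1_{loc}$ and almost everywhere, to
an $\omega$-psh function $\phi_0\leq\varphi_0+2\epsilon\vartheta$.

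By Lemma \ref{lem:poincare}(iii), each inequality in (i) holds for $\phi_0$
almost everywhere. It then holds everywhere, because both sides are
$\omega$-psh. For $(t,w)$ in a fixed polydisc, the function
$e^{-cm\sigma}F_m(e^{\sigma/k}t,e^{\nu\sigma}w)$ is bounded and holomorphic on
the half plane $\operatorname{Re}\sigma\leq0$. It is thus bounded by its
supremum on the imaginary axis. This gives (ii) for $\frac1m\log|F_m|$
uniformly in $m$, and hence for $\phi_0$.

Each coordinate of $u$ is an element of $S$ divided by a power of $\beta$. So
there is an $M$, independent of $\epsilon$, with
$2\vartheta\leq-(M-1)\log|\beta|+O(1)$ over compact subsets of $\bar N$. The
function $\phi=\phi_0+M\epsilon\log|\beta|$ satisfies (i), (ii) and (iii). It
is $a\omega$-psh if $\epsilon$ was chosen small enough.
\end{proof}

\subsection{The tube around a test curve}
Assume that $0<\nu<\nu(C)$. Let $c_1,\dots,c_s$ be the points of
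$C\setminus C^\circ$. Cover $C$ by finitely many small discs, so that each of
$c_0,\dots,c_s$ lies in only one of them. Over a disc with coordinate $t$,
trivialize $\hat C$, choose an orbifold chart of $Z^\circ$, and lift the
section to a curve $\tilde\iota(t)$ in this chart. Let $w$ be the chart
coordinate minus $\tilde\iota(t)$. Near $c_j$ with $j\geq1$ we thus have
\[
w=(\xi-\xi(t),\ y-y(t)),
\]
where the holomorphic function $\xi(t)$ vanishes only at $c_j$. For small $w$
these charts glue to a manifold containing $C$, with normal bundle $\cT$. It
maps to $\bar N$ over $C$, and this map is locally biholomorphic over $N$. We
center $t$ at $c_0$ in the disc containing $c_0$, and identify $z_0$ with the
point $(t,w)=(0,0)$.

\begin{lem}\label{lem:metric}
The bundle $\cT$ has a hermitian metric with curvature $>\nu\omega$ which,
near each of $c_0,\dots,c_s$, is a positive function of $t$ times
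$\sum|w_i|^2$.
\end{lem}
\begin{proof}
Filter $\cT$ so that the subquotients are stable, of slope $>\nu k$. Give
these the metrics of Narasimhan and Seshadri, and rescale so that the
extension forms become small. The resulting metric has curvature $>\nu\omega$
(compare \cite{CF}).

In a coordinate $t$ centered at $c_j$, interpolate linearly between this
metric and the standard one, using a cutoff function
$\chi=\chi_0(\log|t|/\log\delta)$ equal to $1$ for $|t|<\delta^2$ and to $0$
for $|t|>\delta$. As $\delta\to0$, both $\int|d\chi|^2$ and $\int|dd^c\chi|$
tend to $0$. So for small $\delta$ the least eigenvalue of the new curvature
still has integral $>\nu k$. It therefore exceeds a smooth form $\alpha$ of
integral $\nu k$. Finally multiply the metric by $e^{-2f}$, where
$dd^cf=\nu\omega-\alpha$.
\end{proof}

Patch the local functions $\|w\|^2$ given by this metric into one function
$\rho^2$, using a partition of unity on $C$. Near the fibers over
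$c_0,\dots,c_s$ we have $\rho=\|w\|$ exactly. The \emph{tube} is
$\TT=\{\rho<\rho_0\}$, with $\rho_0$ small.

\begin{lem}\label{lem:barrier}
There is a smooth function $\Psi$ on $\TT\setminus\{z_0\}$ such that:
\begin{enumerate}
\item[(i)] $\Psi=\max(k\log|t|,\nu^{-1}\log|w|)+O(1)$ near $z_0$, and
$\Psi\to+\infty$ as $\rho\to\rho_0$.
\item[(ii)] On each fiber, $\Psi$ is a nondecreasing function of $\rho$.
\item[(iii)] At every point there is a complex tangent direction on which
$\omega>0$ and $dd^c\Psi+\omega\leq0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathsf g$ solve $dd^c\mathsf g=k\delta_{c_0}-\omega$ on $C$, and put
$\mathsf r=\nu^{-1}\log\rho$.

Consider first the function $\mathsf r=\nu^{-1}\log\|w\|$ on the total space
of $\cT$. The horizontal lift of a unit vector on $C$ is killed by
$\partial\mathsf r$, and $dd^c\mathsf r+\omega$ is negative on it by Lemma
\ref{lem:metric}. The radial vector field lies in the kernel of
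$dd^c\mathsf r$, and $\partial\mathsf r$ does not vanish on it. So there is a
lift on which $dd^c\mathsf r+\omega<0$ and $\partial\mathsf r$ takes any
prescribed value.

On the tube this statement holds as it stands near the fiber over $c_0$.
Elsewhere $\rho^2=\|w\|^2+O(|w|^3)$, so after rescaling $w$ the function
$\mathsf r$ is $C^2$-close to the model, up to a constant. Hence the statement
holds for prescribed values in a given bounded set, if $\rho_0$ is small. In
particular, at every point with $\rho>0$ the form $dd^c\mathsf r+\omega$ is
negative on some lift killed by $\partial(\mathsf r-\mathsf g)$ (off the fiber
over $c_0$), and on some lift killed by $\partial\mathsf r$.

Put $\mathsf r_0=\nu^{-1}\log\rho_0$, and normalize $\mathsf g$ so that
$\mathsf g<\mathsf r_0-3$. Let $\mathsf m$ be a smooth convex function with
$\mathsf m(x)=0$ for $x\leq-1$ and $\mathsf m(x)=x$ for $x\geq1$. Let $\kappa$
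be smooth and nondecreasing on $(-\infty,\mathsf r_0)$, zero up to
$\mathsf r_0-1$, and unbounded. Define
\[
\Psi=\mathsf g+\mathsf m(\mathsf r-\mathsf g)+\kappa(\mathsf r).
\]
Away from $z_0$, this equals $\mathsf g$ near $C$ and
$\mathsf r+\kappa(\mathsf r)$ near the fiber over $c_0$. So it is smooth, and
(i) and (ii) are clear. Where $\Psi=\mathsf g$, any direction transversal to
the fiber satisfies (iii). Where $\Psi=\mathsf r+\kappa(\mathsf r)$, use the
lift killed by $\partial\mathsf r$. In the remaining region $\kappa=0$, and
\[
dd^c\Psi+\omega=\mathsf m'\,(dd^c\mathsf r+\omega)
+\mathsf m''\,\tfrac i\pi\,\partial(\mathsf r-\mathsf g)\wedge
\bar\partial(\mathsf r-\mathsf g).
\]
There we use the lift killed by $\partial(\mathsf r-\mathsf g)$.
\end{proof}

\subsection{The dimension bound}
We can now prove the central result of this section.

\begin{thm}\label{thm:cone}
If $C$ is a test curve with $\nu(C)>0$, then
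\[
\dim\cH\leq\frac1{\nu(C)^n\vol(R)}.
\]
\end{thm}
\begin{proof}
Suppose not. Then there are $h\leq\dim\cH$, $\nu<\nu(C)$ and $c>1$ with
$h\vol(R)\nu^n>c^{n+1}$. Choose $1<a<a'<c$. Let $\phi$ and $\Psi$ be given by
Proposition \ref{prop:psh} and Lemma \ref{lem:barrier}. By part (iii) of that
lemma,
\begin{equation}\label{eq:nomax}
\Phi-a'\Psi\text{ has no finite local maximum if $\Phi$ is $a\omega$-psh.}
\end{equation}
Indeed, this difference is strictly subharmonic on a small disc in the
direction provided by the lemma.

Remove from $\TT$ the fibers over $c_1,\dots,c_s$, and also the \emph{cuts}
\[
\{\xi/\xi(t)\in(-\infty,0]\}.
\]
For small $\rho_0$ the cuts lie close to these fibers, in the region where
$\rho=\|w\|$. The remaining open set $\TT'$ maps to $N$, and its fibers over
$C^\circ$ are star-shaped about $w=0$. By (H2), the vector $1$ extends to a
single-valued flat section on $\TT'$. By Proposition \ref{prop:psh}(i), the
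germ of $\phi$ at $z_0$ then continues to a single-valued $a\omega$-psh
function $\Phi\not\equiv-\infty$ on $\TT'$.

Let $\sigma$ be the supremum of $\Phi-a'\Psi$. This function tends to
$-\infty$ at $z_0$ because $c>a'$. It also tends to $-\infty$ as
$\rho\to\rho_0$ and as $\beta\to0$, by Proposition \ref{prop:psh}(iii). So
$\sigma$ is finite, and a maximizing sequence accumulates at a point
$q\in\TT\setminus\{z_0\}$ with $\beta(q)\neq0$. By \eqref{eq:nomax} and upper
semicontinuity, $q\notin\TT'$. Hence $q$ lies on a cut, and $\xi(q)\neq0$.

Let $e$ be the order of the chart containing $q$, and let
$\zeta=e^{2\pi i/e}$ act on it by $\xi\mapsto\zeta\xi$. For $z$ near $q$ and
$0\leq r\leq e$, continue $\phi$ to the point $\zeta^rz$ in such a way that
$\arg(\xi/\xi(t))$ arrives near $-\pi+2\pi r/e$. Call the result $\Phi_r(z)$.
These are $a\omega$-psh functions near $q$. We have $\Phi=\Phi_0$ on one side
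of the cut and $\Phi=\Phi_e$ on the other.

Let $0<r<e$. Then $\zeta^rq$ is not on the cut. Moreover
$\rho(\zeta^rq)<\rho(q)$, because $\xi(q)$ is the point of its circle
$|\xi|=\mathrm{const}$ farthest from $\xi(t)$. So for $z$ near $q$ we have
$\zeta^rz\in\TT'$, and by Lemma \ref{lem:barrier}(ii)
\[
\Phi_r(z)-a'\Psi(z)\leq\Phi(\zeta^rz)-a'\Psi(\zeta^rz)\leq\sigma.
\]

The points $\zeta^rz$ have the same image in $N$, and the $e+1$ branches
differ by consecutive powers of a meridian. By (H3), the corresponding vectors
$v$ satisfy a linear relation whose first and last coefficients are nonzero.
Proposition \ref{prop:psh}(i) gives
\[
\Phi_e\leq\max(\Phi_0,\dots,\Phi_{e-1}),\qquad
\Phi_0\leq\max(\Phi_1,\dots,\Phi_e).
\]
Therefore $\Phi_0-a'\Psi$ and $\Phi_e-a'\Psi$ are both at most $\sigma$ on
both sides of the cut. By the mean value inequality the same is true on the
cut. By upper semicontinuity one of them equals $\sigma$ at $q$. This
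contradicts \eqref{eq:nomax}.
\end{proof}

\begin{cor}\label{cor:bmr}
Let $G\subset GL(V)$ be a finite complex reflection group. For all complex
parameters, its Hecke algebra has dimension at most $|G|$.
\end{cor}
\begin{proof}
We may assume that $n=\dim V\geq2$. Take $R=\C[V]^G$, so that
$\vol(R)=1/|G|$, and let $b$ be the discriminant. A general plane in $V$, with
its origin removed, is a test curve with $C=\mathbb P^1$, $L=\mathcal O(1)$
and $\cT=L^{\oplus n}$. Thus $\nu(C)=1$.
\end{proof}

The monodromy of the Dunkl operators yields a quotient of dimension $|G|$
\cite{GGOR}. So in this example Theorem \ref{thm:cone} is an equality at every
value of the parameters.

\section{Log terminal singularities}
\subsection{Introduction}
Let $X$ be a normal affine variety of dimension $n$, and let $\Delta$ be a
divisor with coefficients of the form $1-1/e$, such that $K_X+\Delta$ is
$\mathbb Q$-Cartier. We write $A(v)$ for the log discrepancy of a valuation
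$v$. We assume that $(X,\Delta)$ is klt, which means that $A(v)>0$ for all
divisorial $v$. Let $x\in X$ be a closed point. For $v$ centered at $x$ put
\[
\fa_m(v)=\{f:v(f)\geq m\},\qquad
\vol(v)=\lim_{m\to\infty}\frac{n!}{m^n}\dim\mathcal O_X/\fa_m(v).
\]
The normalized volume is $\hvol(x,X,\Delta)=\inf_vA(v)^n\vol(v)$. It is
positive \cite{Li1}.

Let $D$ be the support of $\Delta$, and let $D_i$ be its analytic branches at
$x$, with coefficients $1-1/e_i$, $e_i\geq2$. Let $\Gamma$ be the fundamental
group of the intersection of $X^{reg}\setminus D$ with a small ball around
$x$. Given monic polynomials $P_i$ of degree $e_i$ with $P_i(0)\neq0$, we
denote by $\cH$ the quotient of $\C[\Gamma]$ by the relations $P_i(\gamma)=0$
for the meridians $\gamma$ of $D_i$.

\begin{thm}\label{thm:main}
For every klt germ $(X,\Delta,x)$ as above and all polynomials $P_i$,
\[
\dim\cH\leq n^n/\hvol(x,X,\Delta).
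\]
\end{thm}

For $n=1$ this is immediate, so let $n\geq2$. We deduce the theorem from
Theorem \ref{thm:cone} as follows:
\begin{enumerate}
\item show that $\cH$ is a quotient of a Hecke algebra of the cone over any
Koll\'ar component $E$;
\item find a test curve on this cone, with $\nu(C)$ bounded below in terms of
the stability threshold of $E$;
\item choose $E$ so that this threshold is nearly $1$ or larger.
\end{enumerate}

We recall the facts needed about Koll\'ar components; see \cite{Xu} and
\cite[\S2]{LX1}. A Koll\'ar component is the unique exceptional divisor $E$ of
a projective birational morphism $Y\to X$ which is an isomorphism outside $x$,
such that $-E$ is $\mathbb Q$-Cartier and relatively ample and
$(Y,E+\Delta_Y)$ is plt. Adjunction gives a log Fano pair $(E,\Delta_E)$,
again with coefficients of the form $1-1/e$. Put $L=-E|_E$ and
$\fa_m=\fa_m(\ord_E)$. Then
\begin{equation}\label{eq:adj}
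-(K_E+\Delta_E)\sim_{\mathbb Q}A(\ord_E)\,L.
\end{equation}
The variety
$\mathcal X=\operatorname{Spec}\bigoplus_{m\in\mathbb Z}\fa_ms^{-m}$ is flat
over the line with coordinate $s$. Its fiber $\mathcal X_s$ is $X$ for
$s\neq0$. Its central fiber is the normal cone
\[
Z=\operatorname{Spec}R,\qquad R=\bigoplus_m\fa_m/\fa_{m+1},\qquad
\vol(R)=\vol(\ord_E).
\]
The specialization $\Delta_Z$ of $\Delta$ makes $(Z,\Delta_Z)$ a klt pair. Off
the vertex and in codimension one, the quotient of the orbifold
$(Z,\Delta_Z)$ by $\C^\times$ is the orbifold $(E,\Delta_E)$, and the former
is the $\C^\times$-bundle of $L^{-1}$ over the latter.

\subsection{Degeneration to a cone}
Let $D_Z$ be the support of $\Delta_Z$.

\begin{lem}\label{lem:degen}
There is a surjection $\pi_1(Z^{reg}\setminus D_Z)\to\Gamma$ which sends the
meridians of each component of $D_Z$ to meridians of a branch of $D$ with the
same coefficient.
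\end{lem}
\begin{proof}
Let $\mathcal D\subset\mathcal X$ be the closure of $D\times\C^\times$. The
coefficients of $\Delta$ are at least $1/2$, and those of $\Delta_Z$ are less
than $1$. Hence $\mathcal D\cap Z$ is generically reduced. So there is an
invariant open set $Z'\subset Z^{reg}$, containing $Z^{reg}\setminus D_Z$ and
with complement of codimension at least two in $Z$, along which both
$\mathcal X$ and $\mathcal D$ are smooth over the line.

Let $K\subset Z'$ be a large sublevel set of a proper nonnegative
semialgebraic function. By semialgebraic triviality, the inclusion of
$K\setminus D_Z$ in $Z^{reg}\setminus D_Z$ is a homotopy equivalence. For
small $s\neq0$, a smooth trivialization of the pair $(\mathcal X,\mathcal D)$
near $K$ gives an embedding $j_s:K\to\mathcal X_s=X$ with
$j_s^{-1}(D)=K\cap D_Z$. Its image shrinks to $x$ as $s\to0$. This defines the
homomorphism, and it has the stated effect on meridians.

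To prove surjectivity, choose a divisible $m$ and $f_1,\dots,f_n\in\fa_m$
which generate $\mathcal O_Y(-mE)$ along $E$. They define a finite germ
$f:(X,x)\to(\C^n,0)$, and their initial forms define a finite map
$f_0:Z\to\C^n$. Let $B\subset\C^n$ be a hypersurface germ which contains the
branch locus of $f$ and the images of $D$ and $X^{sing}$. Let $\Lambda$ be a
general plane through $0$. The cone $f_0(Z\setminus Z')$ has codimension at
least two, so the compact set
\[
\Sigma_0=f_0^{-1}(\Lambda\cap\{|z|=1\})
\]
lies in $Z'$. We may assume that it lies in the interior of $K$.

Put $\Sigma_s=f^{-1}(\Lambda\cap\{|z|=|s|^m\})$. Every $g\in\fa_l$ satisfies
$|g|=O(|f|^{l/m})$ near $x$. Hence the sets $\Sigma_s\subset\mathcal X_s$ stay
bounded as $s\to0$, and they accumulate only on $\Sigma_0$. Thus
$\Sigma_s\subset j_s(K)$ for small $s$.

By the local Zariski theorem of Hamm and L\^e \cite{HL}, the fundamental group
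of $(\Lambda\cap\{|z|=|s|^m\})\setminus B$ maps onto the local fundamental
group of $\C^n\setminus B$. Pass to the connected covering defined by $f$. We
find that $\Sigma_s\setminus f^{-1}(B)$ is connected, and that its fundamental
group maps onto the local fundamental group of $X\setminus f^{-1}(B)$. The
latter maps onto $\Gamma$.
\end{proof}

Choose a nonzero homogeneous $b\in R$ of positive degree which vanishes on
$D_Z$ and on $Z^{sing}$. To the components of $D_Z$ attach the corresponding
polynomials $P_i$, and to the other components of $\{b=0\}$ the polynomial
$T-1$. By the lemma, $\cH$ is a quotient of the resulting Hecke algebra of
$Z$.

\subsection{The slope estimate}
The stability threshold of $(E,\Delta_E)$ is
\[
\delta(E,\Delta_E)=\inf_uA_{E,\Delta_E}(u)/S_{E,\Delta_E}(u).
\]
Here $u$ runs over the divisorial valuations, and $S_{E,\Delta_E}(u)$ is the
expected order of vanishing of $-(K_E+\Delta_E)$ along $u$. The threshold is
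positive \cite{BJ}. A log Fano pair with $\delta>1$ has a K\"ahler--Einstein
metric \cite{LTW}. Its potential is bounded, and is smooth on a dense Zariski
open set \cite{BBEGZ}.

The orbifold tangent bundle of $Z$ descends to the Atiyah extension
\begin{equation}\label{eq:atiyah}
0\to\mathcal O\to\cT\to T\to0
\end{equation}
of $L$ on the orbifold $(E,\Delta_E)$. It is defined outside codimension two,
and does not change if $L$ is replaced by a multiple. Put $d=n-1$.

\begin{prop}\label{prop:slope}
Let $\tau$ be rational, with $0<\tau<\min(1,\delta(E,\Delta_E))$, and put
$M=-\tau(K_E+\Delta_E)$. Every torsion free quotient $Q$ of $\cT$ satisfies
\[
c_1(Q)\cdot M^{d-1}\geq\operatorname{rank}(Q)\,M^d/n.
\]
\end{prop}
\begin{proof}
Let $H$ be a general member of $|-m(K_E+\Delta_E)|$, with $m$ large and
divisible, and put $B=\Delta_E+\frac{1-\tau}mH$. Then
$-(K_E+B)\sim_{\mathbb Q}M$, so $S_{E,B}=\tau S_{E,\Delta_E}$. Since
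$(E,\Delta_E+H)$ is log canonical, $A_{E,B}\geq(1-1/m)A_{E,\Delta_E}$. Hence
$\delta(E,B)>1$, and $(E,B)$ has a K\"ahler--Einstein metric.

Let $\mathcal Y$ be a projective log resolution of $(E,B)$, with the orbifold
structure prescribed by $\Delta_E$ along its strict transform. We write $M$
also for the pullback, and extend \eqref{eq:atiyah} to $\mathcal Y$ as the
Atiyah extension of a multiple of $M$. We have
$K_{\mathcal Y}+M\equiv\sum a_jF_j$ with $a_j>-1$, where each $F_j$ is either
exceptional or has $a_j<0$. Let $\sigma_j$ be the section defining $F_j$, and
$\theta_j$ the curvature of a metric on its line bundle. Let $\theta\geq0$ be
a smooth form in the class $M$, and $\omega_0$ a K\"ahler form on
$\mathcal Y$. The K\"ahler--Einstein metric is
$\omega_\infty=\theta+dd^c\varphi$, with
\[
\omega_\infty^d=e^{-2\varphi}\prod|\sigma_j|^{2a_j}\,dV.
\]
Here $dV$ is a smooth volume form with Ricci form $\theta-\sum a_j\theta_j$.

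Choose a divisor $\Sigma$ in the pullback of a linear system $|rM|$ which
contains the $F_j$, such that $\omega_\infty$ is a smooth K\"ahler form off
$\Sigma$. Let $\phi_\Sigma$ be the associated $\theta$-psh function with
logarithmic poles along $\Sigma$. Let $\psi_l$ be a regularized maximum of
$(1-1/l)\varphi+\phi_\Sigma/l$ and the constant $-\sup|\varphi|-2$. These are
smooth, uniformly bounded $\theta$-psh functions, and they converge smoothly
to $\varphi$ off $\Sigma$. Put $\beta_l=\theta+dd^c\psi_l\geq0$. By Yau's
theorem for orbifolds there are K\"ahler forms $\omega_l$ in the class of
$\theta+\omega_0/l$ with
\[
\omega_l^d=C_l\,e^{-2\psi_l}\prod(|\sigma_j|^2+1/l)^{a_j}\,dV.
\]
Dominated convergence shows that $C_l\to1$ and that
$\omega_l^d\to\omega_\infty^d$ in $L^1$. A direct computation gives
\begin{equation}\label{eq:ric}
\operatorname{Ric}(\omega_l)=\beta_l-\sum a_j\Theta_{j,l},\qquad
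\Theta_{j,l}=\frac{\theta_j}{1+l|\sigma_j|^2}+\Theta_{j,l}^+,
\end{equation}
where $\Theta_{j,l}$ represents the class of $F_j$, and
$\Theta^+_{j,l}\geq0$.

Consider the nonnegative endomorphism $\mathsf b_l=\omega_l^{-1}\beta_l$. Its
determinant tends to $1$ locally uniformly off $\Sigma$, while
$\int\tr(\mathsf b_l)\,\omega_l^d\to d\,M^d$. The function
$\tr\mathsf b-d-\log\det\mathsf b$ is nonnegative, vanishes only at
$\mathsf b=1$, and grows at least linearly. Integrating it over an exhaustion
of $\mathcal Y\setminus\Sigma$ by compact sets, we obtain
\begin{equation}\label{eq:lone}
\int|\mathsf b_l-1|\,\omega_l^d\to0.
\end{equation}
So $\omega_l\to\omega_\infty$ almost everywhere, along a subsequence. As
$\varphi$ is bounded, the measure $\omega_0\wedge\omega_\infty^{d-1}$ has no
mass on $\Sigma$, and its total mass is the limit of those of
$\omega_0\wedge\omega_l^{d-1}$. By Scheff\'e's lemma these measures converge
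in $L^1$. Hence
\[
\int(1+l|\sigma_j|^2)^{-1}\omega_0\wedge\omega_l^{d-1}\to0.
\]
If $F_j$ is exceptional then $F_j\cdot M^{d-1}=0$, and it follows that
$\int\Theta_{j,l}^+\wedge\omega_l^{d-1}\to0$. For the other $F_j$ we have
$-a_j\Theta^+_{j,l}\geq0$. Now \eqref{eq:ric} and \eqref{eq:lone} show that
\begin{equation}\label{eq:ric2}
\operatorname{Ric}(\omega_l)\geq(1-\eta_l)\,\omega_l,\qquad
\eta_l\geq0,\qquad\int\eta_l\,\omega_l^d\to0.
\end{equation}

Let $\gamma_l$ be the $\omega_l$-harmonic form in the class $M$, and put
$\mathsf c_l=\omega_l^{-1}\gamma_l$. The harmonic form
$\alpha=\gamma_l-\omega_l$ has constant trace, and
\[
\int|\alpha|^2\omega_l^d=\int(\tr\alpha)^2\omega_l^d
-d(d-1)\int\alpha^2\wedge\omega_l^{d-2}.
\]
The right hand side depends only on cohomology classes, and the class of
$\alpha$ is that of $-\omega_0/l$. Thus
$\int|\mathsf c_l-1|^2\omega_l^d\to0$.

Realize $\cT$ as the smooth bundle $\mathcal O\oplus T$, with a multiple of
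$\gamma_l$ as extension form. Give it the direct sum of the trivial metric and
$\omega_l$. Since $\gamma_l$ is harmonic, the mean curvature is block
diagonal. For the appropriate multiple its two blocks are
\[
\tfrac1n\tr(\mathsf c_l^2)\qquad\text{and}\qquad
\omega_l^{-1}\operatorname{Ric}(\omega_l)-\tfrac1n\mathsf c_l^2.
\]
By \eqref{eq:ric2} both are at least $d/n$, up to errors which tend to $0$ in
$L^1(\omega_l^d)$. Extend $Q$ to a torsion free quotient on $\mathcal Y$. The
Chern--Weil inequality for quotient sheaves gives
\[
c_1(Q)\cdot[\omega_l]^{d-1}\geq\frac1d\cdot\frac dn\,
\operatorname{rank}(Q)\,[\omega_l]^d-o(1).
\]
Let $l\to\infty$.
\end{proof}

\begin{cor}\label{cor:curve}
For such $\tau$, the cone $Z$ has a test curve with
$\nu(C)\geq\tau A(\ord_E)/n$.
\end{cor}
\begin{proof}
Choose a finite normal Galois cover $E'\to E$ whose ramification indices along
$\Delta_E$ are divisible by the orbifold orders. Outside codimension two it
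lifts to the orbifold, so $L$ and $\cT$ pull back to $E'$. The
Harder--Narasimhan filtration of the pullback of $\cT$ is Galois invariant,
and therefore comes from a filtration of $\cT$. So the inequality of
Proposition \ref{prop:slope} also holds on $E'$.

Let $C\subset E'$ be a general complete intersection curve of high multiples
of $M$ (if $d=1$, let $C=E'$). It avoids the subsets of codimension two that
were discarded, so it is a test curve. By the restriction theorem \cite{Fl},
the factors of the filtration remain semistable on $C$. Hence, by
\eqref{eq:adj},
\[
\nu(C)\geq\frac{M^d}{n\,L\cdot M^{d-1}}=\frac{\tau A(\ord_E)}n.\qedhere
\]
\end{proof}

Combining this with Lemma \ref{lem:degen} and Theorem \ref{thm:cone}, we find
for every Koll\'ar component that
\begin{equation}\label{eq:delta}
\dim\cH\leq\frac{n^n}{\min(1,\delta(E,\Delta_E))^n\,A(\ord_E)^n\vol(\ord_E)}.
\end{equation}
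Koll\'ar components always exist \cite{Xu}, so this already proves that $\cH$
is finite dimensional.

\subsection{The normalized volume}
Since $A(\ord_E)^n\vol(\ord_E)\geq\hvol(x,X,\Delta)$, Theorem \ref{thm:main}
follows from \eqref{eq:delta} and the next lemma.

\begin{lem}
For every $\tau<1$ there is a Koll\'ar component $E$ over $x$ with
$\delta(E,\Delta_E)\geq\tau$.
\end{lem}
\begin{proof}
We use two known results. The first is the stable degeneration theorem
\cite{XZ2}, together with \cite[\S\S2--3]{LX2}. There is a klt pair
$(X_0,\Delta_0)$ with a torus action and a Reeb vector $\xi$, such that the
weight valuation $\wt_\xi$ minimizes the normalized volume at the vertex of
$X_0$. Moreover, for every rational $\xi'$ close to $\xi$, the pair
$(X_0,\Delta_0)$ graded by a multiple of $\xi'$ is the cone $(Z,\Delta_Z)$ of a
Koll\'ar component $E$ over $x$.

The second is the K-semistability of minimizers \cite[\S3]{XZ1}. For
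valuations $v,w$ centered at a klt point, with finite log discrepancy, put
\[
S(v;w)=\frac{n+1}n\,\frac{A(v)}{\vol(v)}\lim_{m\to\infty}
\frac{n!}{m^{n+1}}\sum_{i\geq1}\dim\frac{\fa_i(w)+\fa_m(v)}{\fa_m(v)}.
\]
This is unchanged when $v$ is rescaled. If $v$ minimizes the normalized
volume, then $A(w)\geq S(v;w)$ for all $w$.

We apply this on $X_0$. Given $\eta>0$, we have
$\wt_{\xi'}\geq(1-\eta)\wt_\xi$ for $\xi'$ close to $\xi$. Then
$\fa_m(\wt_{\xi'})\supset\fa_{m/(1-\eta)}(\wt_\xi)$. So the limit in
$S(\wt_{\xi'};w)$ is at most $(1-\eta)^{-n-1}$ times the limit in
$S(\wt_\xi;w)$. The functions $A$ and $\vol$ are continuous on the Reeb cone.
Hence, for rational $\xi'$ close enough to $\xi$,
\[
A(w)\geq\tau\,S(\wt_{\xi'};w)\qquad\text{for all }w.
\]

Let $E$ be the corresponding Koll\'ar component, and let $u$ be a divisorial
valuation over $E$. For $s>0$ define a valuation on $R$ by
$w_s(\sum f_l)=\min_l(sl+u(f_l))$, where $f_l\in R_l$ is viewed as a section
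of $lL$. Since the cone is a $\C^\times$-bundle over the orbifold
$(E,\Delta_E)$, equation \eqref{eq:adj} gives
\[
A(w_s)=sA(\ord_E)+A_{E,\Delta_E}(u).
\]
The average value of $u$ on an adapted basis of $R_l$ is
$l\,S_{E,\Delta_E}(u)/A(\ord_E)+o(l)$. Summing over $l$, we get
\[
S(\wt_{\xi'};w_s)=sA(\ord_E)+S_{E,\Delta_E}(u).
\]
Letting $s\to0$, we conclude that
$A_{E,\Delta_E}(u)\geq\tau S_{E,\Delta_E}(u)$.
\end{proof}

\subsection{Local systems and log Fano pairs}
The modules over $\cH$ are the local systems near $x$ whose monodromy around
each $D_i$ is annihilated by $P_i$. So Wedderburn's theorem gives the
following.

\begin{cor}
On a klt germ, every irreducible local system with these local monodromies has
finite rank. There are finitely many of them, and their ranks $r_j$ satisfy
$\sum r_j^2\leq n^n/\hvol(x,X,\Delta)$.
\end{cor}

For instance, this applies to relations of degree $e$ on the complement of any
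reduced hypersurface in $\C^n$ with log canonical threshold $>1-1/e$ at the
origin. It also applies to any central arrangement with multiplicities $e_H$
such that $\sum_{H\supset F}(1-1/e_H)<\operatorname{codim}F$ for every proper
flat $F$.

\begin{cor}
Let $(X,\Delta)$ be a projective klt pair with $-(K_X+\Delta)$ ample and
$\Delta=\sum(1-1/e_i)D_i$. The quotient of
$\C[\pi_1(X^{reg}\setminus\bigcup D_i)]$ by relations of degree $e_i$ on the
meridians of $D_i$ is finite dimensional. Its dimension is bounded
independently of the relations.
\end{cor}
\begin{proof}
The affine cone over $(X,\Delta)$ with respect to a Cartier multiple of
$-(K_X+\Delta)$ is klt, with the same multiplicities. The group $\Gamma$ of
its vertex maps onto the fundamental group in question, and meridians go to
meridians.
\end{proof}

For every finite $G\subset GL(V)$, the quotient $V/G$ with its branch divisor
has normalized volume $n^n/|G|$ \cite{XZ1}. So the group algebra $\C[G]$
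attains the bound of Theorem \ref{thm:main}. Nor can klt be weakened to log
canonical. Three concurrent lines in $\C^2$ with $e_i=3$ form a log canonical
pair, and for $P_i=T^3-1$ the algebra $\cH$ maps onto the group algebra of the
infinite triangle group $(3,3,3)$. We have not determined all cases of
equality.

\begin{qu}
If equality holds in Theorem \ref{thm:main} for some polynomials $P_i$, is the
germ a quotient $V/G$ with its branch divisor?
\end{qu}

For smooth $X$, a positive answer would single out the discriminants of
complex reflection groups by the size of their Hecke algebras.

\end{document}
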